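\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\BP}{{\bf P}}
\newcommand{\ee}{{\bf e}}
\newcommand{\bq}{{\bf q}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\sN}{{\sf N}}
\newcommand{\sP}{{\sf P}}
\newcommand{\pt}{{\rm pt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hilb}{Hilb}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\Box$\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
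\newtheorem{Remark}{Remark}[section]

\begin{document}

\begin{center}
\Large
{\bf On the 2-sectional Partition Function\\ of Schoen's Calabi-Yau 3-folds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}
\begin{quote}
{\footnotesize We prove a closed formula for the Gromov-Witten invariants of Schoen's Calabi-Yau 3-fold in all classes of degree two over $\BP^1$, in all genera and with all 19 K\"ahler parameters kept. The partition function is a sum of nine terms built from the theta function of $E_8$, a theta series in four summation variables and a Borcherds product. Formulas of this kind were known in degree one. We also show that in each degree from two to six the partition function is determined by those of lower degree, through modularity and the Gopakumar-Vafa formula.}
\end{quote}

\section{Introduction}\label{s:intro}

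Let $W=S_1\times_{\BP^1}S_2$ be Schoen's Calabi-Yau 3-fold, the fiber product of two generic rational elliptic surfaces. A curve class of degree $k$ over $\BP^1$ is said to be {\em $k$-sectional}. Our aim is to compute the Gromov-Witten invariants of all 2-sectional classes in every genus.

Hosono, Saito and Stienstra \cite{HSS} found that the 1-sectional part of the genus zero prepotential is governed by the product of two copies of $\Theta_{E_8}/\eta^{12}$. They assumed a conjecture on the contribution of the nodal fibers. The factor $\eta^{-12}$ was established by Bryan and Leung \cite{BL}, and Oberdieck and Pixton \cite{OP2} extended the formula to all genera by means of the Igusa cusp form $\chi_{10}$. For $k\geq2$ they proved that the potential of each fixed genus is a quasi-Jacobi form, and they left open the relation of the sum over all genera to Siegel modular forms.

We proceed in three steps.
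\begin{itemize}
\item We transform curves in $W$ into sheaves on reducible surfaces. Wall-crossing for these sheaves, together with \cite{OP2}, shows that the sum over all genera converges to a meromorphic Jacobi form once the class in $S_1$ is fixed.
\item For $2\leq k\leq6$ we show that these Jacobi forms are determined by their poles and by the symmetry between $S_1$ and $S_2$.
\item For $k=2$ we construct a function with the required properties.
\end{itemize}

To state the results, let $Z_k(\tau_1,\tau_2,z,x_1,x_2)$ be the $k$-sectional part of the partition function, defined in (\ref{eq:Z}) below. Here $q_i=e^{2\pi i\tau_i}$ and $x_i\in E_8\otimes\C$ record the class in $S_i$. The genus is recorded by $u=2\pi z$, and $y=e^{iu}$. Write the even Jacobi theta functions as
$$
\theta_j(\tau,z)=\sum_{a\in\Lambda_j}\epsilon_j(a)q^{a^2/2}y^a,\qquad \theta_j=\theta_j(\tau,0)\qquad(j=2,3,4),
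$$
where $\Lambda_2=\Z+\frac12$, $\Lambda_3=\Lambda_4=\Z$, $\epsilon_2=\epsilon_3=1$ and $\epsilon_4(a)=(-1)^a$. For $i,j\in\{2,3,4\}$ put
\begin{equation}\label{eq:ell}
\ell_{ij}=\sum_{a,b\in\Lambda_i}\ \sum_{c,d\in\Lambda_j}\epsilon_i(a)\epsilon_i(b)\epsilon_j(c)\epsilon_j(d)\,
q_1^{\frac{a^2+b^2}2}q_2^{\frac{c^2+d^2}2}y^{ac+ad+bc-bd}.
\end{equation}
From the theta function $\Theta=\Theta_{E_8}$ we form
$$
\Theta^{(2)}=\Theta(2\tau,2x),\qquad
\Theta^{(3)}=\tfrac1{16}\Theta\left(\tfrac{\tau+1}2,x\right),\qquad
\Theta^{(4)}=\tfrac1{16}\Theta\left(\tfrac\tau2,x\right).
$$
Finally let $\xi_j=\theta_j(\tau,z)/\theta_j$, and consider the weak Jacobi form
\begin{equation}\label{eq:phi}
\phi_{0,2}=2(\xi_2^2\xi_3^2+\xi_3^2\xi_4^2+\xi_4^2\xi_2^2)=\sum_{n,l} c(n,l)q^ny^l=y+4+y^{-1}+O(q)
\end{equation}
of weight 0 and index 2. Its Borcherds product
\begin{equation}\label{eq:Delta}
\Delta_2=(q_1q_2)^{1/4}(y^{1/2}-y^{-1/2})\prod_{\substack{n_1,n_2\geq0\\ n_1+n_2>0}}\ \prod_{l\in\Z}(1-q_1^{n_1}q_2^{n_2}y^l)^{c(n_1n_2,l)}
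\end{equation}
is the paramodular form of weight 2 and level 2 of Gritsenko and Nikulin \cite{GN}.

\begin{Theorem}\label{t:main}
The 2-sectional partition function of $W$ is
\begin{equation}\label{eq:main}
Z_2=\frac{128}{\Delta_2^{\,4}}\sum_{i,j=2}^4(-1)^{i+j}\,\frac{\Theta^{(i)}(\tau_1,x_1)\,\Theta^{(j)}(\tau_2,x_2)}{\ell_{ij}^{\,2}}.
\end{equation}
\end{Theorem}

In genus zero this gives the term of the prepotential which follows the one computed in \cite{HSS} (Corollary~\ref{c:genus0}). We deduce Theorem~\ref{t:main} from the following characterization, whose terms are defined in Section~\ref{s:schoen}.

\begin{Theorem}\label{t:unique}
Let $2\leq k\leq6$, and let $R_k$ be the contribution of disconnected curves and multiple covers to $Z_k$, which is given in terms of $Z_0,\dots,Z_{k-1}$ by $(\ref{eq:GV})$. Then $Z_k$ is the only admissible series of degree $k$ for which all coefficients of $(2-y-y^{-1})(Z_k-R_k)$ are Laurent polynomials in $y$.
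\end{Theorem}

So the invariants with $k\leq1$ determine those with $k\leq6$ in all genera. One would like a formula such as (\ref{eq:main}) for every $k$. We have not found one for $k\geq3$, and our uniqueness argument does not suffice for $k\geq7$.

The paper is organized as follows. Section~\ref{s:schoen} collects notation and the known results that we use. In Sections~\ref{s:sheaves} and \ref{s:count} we prove the Jacobi property. Theorem~\ref{t:unique} is proved in Section~\ref{s:unique} and Theorem~\ref{t:main} in Section~\ref{s:two}. Section~\ref{s:prep} contains the genus zero formula and a small table. The Appendix proves an identity for $\Theta_{E_8}$.

We end with some related work and the sources of our methods. In genus zero the invariants of $W$ can be computed by mirror symmetry (see \cite{BKOS}), and the modular identity conjectured in \cite{HSS} was proved by Zagier \cite{Za}. For a non-generic fiber product, the banana manifold, the 1-sectional genus zero potential is computed in \cite{Ban}.

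The Jacobi property was conjectured by Huang, Katz and Klemm \cite{HKK}, who also proposed using it to compute partition functions. Its modular half is in \cite{OP2}. Its elliptic half was proved by Oberdieck and Shen \cite{OS} for reduced classes in the base. Almost none of the classes that we need are reduced, so we include a proof. It follows the scheme of lexicographic slopes and re-expansion of Beentjes, Calabrese and Rennemo \cite{BCR}. Transforms of vertical sheaves were studied by Diaconescu \cite{Di}.

Playing the symmetry in $q_1,q_2$ against an order of vanishing is Aoki's method \cite{Ao}, and the Igusa cusp form conjecture was also proved through a uniqueness theorem \cite{OP1}. The lowest term of (\ref{eq:main}) in $q_1$ concerns curves in a single rational elliptic surface. Physicists have computed it as the elliptic genus of two E-strings \cite{HLV,KKLPV}, and the functions $\Theta^{(j)}$ appear in that context in \cite{MNVW}.

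\section{Schoen's Calabi-Yau 3-folds and their partition functions}\label{s:schoen}

Let $p_i:W\to S_i$ be the projections. We assume that the singular fibers of $S_1$ and $S_2$ are irreducible nodal curves over disjoint sets of points. Denote by $\sigma$ the zero section and by $F$ the fiber class of either surface, so that $H_2(S_i,\Z)=\Z\sigma\oplus\Z F\oplus E_8(-1)$. For a class $\alpha$ let $\lambda(\alpha)$ be its component in $E_8$, and put $k=\alpha\cdot F$, $n(\alpha)=\alpha\cdot(\sigma+\frac12F)$ and
\begin{equation}\label{eq:m}
m(\alpha)=\tfrac12\alpha\cdot(\alpha-F)=k\left(n(\alpha)-\tfrac12\right)-\tfrac12|\lambda(\alpha)|^2\ \in\Z.
\end{equation}
A curve class $\beta$ on $W$ is determined by the classes $\alpha_i=p_{i*}\beta$, which have the same degree $k$. With $\ee(t)=e^{2\pi it}$ we set
$$
\bq^\beta=q_1^{n(\alpha_1)}q_2^{n(\alpha_2)}\,\ee\big((\lambda(\alpha_1),x_1)+(\lambda(\alpha_2),x_2)\big).
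$$
If $N_{g,\beta}$ are the Gromov-Witten invariants of $W$, then $Z_k$ is defined by
\begin{equation}\label{eq:Z}
\sum_{k\geq0}Z_k\,p^k=(q_1q_2)^{-1/2}\exp\Big(\sum_{g\geq0,\ \beta\neq0}N_{g,\beta}\,u^{2g-2}p^{k(\beta)}\bq^\beta\Big).
\end{equation}
For $\alpha\in H_2(S_1,\Z)$ of degree $k$, let $Z_\alpha(\tau,z,x)$ be the coefficient of the monomial $q_1^{n(\alpha)-1/2}\ee((\lambda(\alpha),x_1))$ in $Z_k$. Here we write $\tau,x,q$ for $\tau_2,x_2,q_2$.

We shall use two transformation laws. The first is
\begin{equation}\label{eq:xlaw}
\phi(\tau,z,x+\lambda\tau+\mu)=\ee\big(-\tfrac k2|\lambda|^2\tau-k(\lambda,x)\big)\,\phi(\tau,z,x)\qquad(\lambda,\mu\in E_8).
\end{equation}
It says that $\phi$ is a combination, with coefficients independent of $x$, of the series
$$
\Theta_{k,\mu}(\tau,x)=\sum_{v\in\mu+kE_8}q^{|v|^2/2k}\,\ee((v,x)),\qquad \mu\in E_8/kE_8 .
$$
These transform under $SL_2(\Z)$ with weight 4 by a unitary representation, and $\Theta=\Theta_{1,0}$. The second law is
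\begin{equation}\label{eq:modlaw}
\phi\Big(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d},\frac x{c\tau+d}\Big)
=\frac{\xi^{k+1}}{(c\tau+d)^{6}}\,\ee\Big(\frac{c\,(mz^2+\frac k2(x,x))}{c\tau+d}\Big)\phi(\tau,z,x)
\end{equation}
for all elements of $SL_2(\Z)$, where $\xi=\pm1$ is the character of $\eta^{12}$.

The following results are known.

\begin{Theorem}\label{t:known}
\begin{enumerate}
\item {\rm \cite[Theorem 1, Corollary 1]{OP2}} The series $Z_k$ is symmetric in $(\tau_1,x_1)$ and $(\tau_2,x_2)$. Each coefficient of $Z_\alpha$ as a Laurent series in $z$ is a holomorphic function of $(\tau,x)$ with at most a pole at $q=0$. As such a Laurent series, $Z_\alpha$ satisfies $(\ref{eq:xlaw})$ and $(\ref{eq:modlaw})$ with $m=m(\alpha)$.
\item {\rm \cite[Section 0.2]{OP2}} With $\chi_{10}=q_1q_2(y-2+y^{-1})+\cdots$ we have
$$
Z_0=\frac1{\eta(\tau_1)^{12}\eta(\tau_2)^{12}},\qquad Z_1=-\frac{\Theta(\tau_1,x_1)\Theta(\tau_2,x_2)}{\chi_{10}}.
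$$
\item {\rm \cite{PP}} The coefficient of $(q_1q_2)^{-1/2}\bq^\beta$ in $Z_k$ is a rational function of $y$. Its expansion at $y=0$ is the stable pair series $\sum_jP_{j,\beta}(-y)^j$.
\item {\rm \cite{IP,DIW}} There are integers $n_{g,\beta}$, zero for fixed $\beta$ and large $g$, such that the series $G_k=\sum_{k(\beta)=k}\sum_{g\geq0} n_{g,\beta}(2-y-y^{-1})^{g-1}\bq^\beta$ satisfy
\begin{equation}\label{eq:GV}
\sum_{k\geq0}Z_kp^k=Z_0\exp\Big(\sum_{k,a\geq1}\frac{p^{ak}}aG_k(a\tau_1,a\tau_2,az,ax_1,ax_2)\Big).
\end{equation}
\end{enumerate}
\end{Theorem}

Part 3 applies because $W$ is a complete intersection in $\BP^1\times\BP^2\times\BP^2$. We put $R_k=Z_k-Z_0G_k$. By (\ref{eq:GV}) it depends only on $Z_0,\dots,Z_{k-1}$.

\begin{Definition}{\rm
Let $\theta_1$ be the odd Jacobi theta function. For $k\geq1$, let $\Jac_{k,m}$ be the space of meromorphic functions $\phi(\tau,z,x)$ of period 1 in $z$ which satisfy (\ref{eq:xlaw}) and (\ref{eq:modlaw}), and for which some product $\theta_1(\tau,Nz)^c\phi$ with $N,c\geq1$ is holomorphic with at most a pole at $q=0$.

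A formal sum of $k$-sectional monomials $(q_1q_2)^{-1/2}\bq^\beta$ with coefficients in $\C(y)$ is {\em admissible of degree $k$} if it is symmetric in $(\tau_1,x_1)$ and $(\tau_2,x_2)$, and if its coefficient at each $\alpha$ is the $q$-expansion of an element of $\Jac_{k,m(\alpha)}$.}
\end{Definition}

Replacing $z$ by $z+\tau$ in the law for $\tau\mapsto-1/\tau$, we see that every $\phi\in\Jac_{k,m}$ also satisfies
\begin{equation}\label{eq:zlaw}
\phi(\tau,z+\tau,x)=q^{-m}y^{-2m}\phi(\tau,z,x).
\end{equation}
The next two sections prove the following.

\begin{Proposition}\label{p:adm}
The series $Z_k$ is admissible for every $k\geq1$.
\end{Proposition}

\section{Sheaves on a section and vertical surfaces}\label{s:sheaves}

Write $\pi:W\to S$ for $p_1:W\to S_1$. This is a flat elliptic fibration with integral fibers. Let $f$ be a fiber and let $\Sigma=p_2^{-1}(\sigma)\cong S$ be the section, whose normal bundle is $K_S=-F$. Fix a very ample divisor $H$ on $S$ such that $\Sigma+\pi^*H$ is ample. The {\em class} of a complex means its Chern character.

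A sheaf is {\em vertical} if its support does not dominate $S$, and is a {\em fiber sheaf} if its support has finite image in $S$. If $A$ is vertical, then $\ch_1(A)=\pi^*\gamma$, and we put
$$
\rho(A)=H\cdot\gamma,\qquad d(A)=\pi^*H\cdot\ch_2(A),\qquad e(A)=\Sigma\cdot\ch_2(A).
$$
Pairs of numbers are ordered lexicographically. If $\dim A\leq1$, then $\rho=0$ and $(d,e)\geq(0,0)$, with $d=0$ exactly for fiber sheaves. If $\dim A=2$, we put $\nu(A)=(d/\rho,e/\rho)$.

Let $t=(r,s)$ with $r\in\Q$ and $s\in\Z\cup\{\pm\infty\}$. Let $\cT_t$ consist of the vertical sheaves whose 2-dimensional quotients all have $\nu\geq t$. Let $\cF_t$ consist of the vertical sheaves whose nonzero subsheaves are all 2-dimensional with $\nu<t$. This is a torsion pair on vertical sheaves. Indeed, $\cT_t$ is closed under quotients and extensions, and in a pure 2-dimensional vertical sheaf a subsheaf with $\nu\geq t$ and minimal $\rho$ lies in $\cT_t$. For finite $s$ we put $\cW_{r,s}=\cT_{(r,s)}\cap\cF_{(r,s+1)}$.

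\begin{Definition}{\rm
A {\em $t$-sheaf} is a 2-dimensional sheaf $G$ with $\ch_1(G)=\Sigma+\pi^*\alpha$ for some $\alpha$, such that $\Hom(\cT_t,G)=0=\Hom(G,\cF_t)$. Its {\em type} is the pair $(\alpha,\pi_*\ch_2(G))$.}
\end{Definition}

Such a sheaf is pure. Restriction to the generic fiber shows that its support cycle is $\Sigma+\sum_Ca_C\pi^*C$, where the $C\subset S$ are integral curves and $\sum a_CC$ has class $\alpha$. The largest vertical subsheaf $G_v$ lies in $\cF_t$, and $G/G_v=I_Z(D)$ for a divisor $D$ and a finite subscheme $Z$ of $\Sigma$. The quotient $G^v$ of $G$ by its largest subsheaf supported on $\Sigma$ is pure, lies in $\cT_t$ and contains $G_v$. An endomorphism of $G$ which vanishes at the generic point of $\Sigma$ has image in $\cT_t\cap\cF_t=0$. Hence $G$ is simple.

For fixed $\alpha$ put $N=2\,(H\cdot\alpha)!$. Vertical 2-dimensional subquotients of $G$ have $d/\rho\in\frac1N\Z$. Therefore, for $r\in\frac1N\Z$,
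\begin{equation}\label{eq:slide}
\text{the conditions for $(r,+\infty)$ and for $(r+\tfrac1N,-\infty)$ are the same.}
\end{equation}

Now fix $r=b/a$ in lowest terms, with $a>0$. By \cite[Theorem 1.2 and Sections 8, 9]{BM}, the stable sheaves of rank $a$ and degree $b$ on the fibers of $\pi$ give a smooth projective 3-fold $Y$, flat over $S$, and equivalences
$$
\Psi:D^b(Y)\to D^b(W),\qquad\Phi:D^b(W)\to D^b(Y),\qquad\Psi\Phi\cong[-1],\quad\Phi\Psi\cong[-1].
$$
Their kernels are sheaves on $W\times_SY$, flat over both factors, and that of $\Psi$ is the universal sheaf. Both functors take a sheaf to a complex in degrees 0 and 1. A sheaf is called WIT$_i$ if its transform lies in degree $i$. Every sheaf $E$ has a WIT$_0$ subsheaf $E_0$ with WIT$_1$ quotient $E_1$. Moreover $\Phi^iE=\Phi^iE_i$ is WIT$_{1-i}$, and likewise for $\Psi$. The property WIT$_0$ passes to quotients, WIT$_1$ passes to subsheaves, and sheaves finite over $S$ are WIT$_0$. We fix an ample class $\omega$ on $Y$ and put $L(E)=-\omega\cdot\ch_2(\Phi E)$.

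\begin{Lemma}\label{l:wit}
Let $A$ be a vertical {\rm WIT}$_i$ sheaf on $W$. Then $(-1)^i(d(A)-r\rho(A))\geq0$, with equality if and only if $\dim\Phi^iA\leq1$. If $i=0$ and equality holds, then $A$ is a fiber sheaf. In particular all sheaves in $\cF_{(r,+\infty)}$ are {\rm WIT}$_1$.
\end{Lemma}

\pf We have $[A]-[A(-\pi^*H)]=\rho[\cO_f]+d[\cO_\pt]$. The functor $\Phi$ commutes with twisting by $H$, and sends this class to
$$
-(\rho/a)[\cO_\pt]+(d-r\rho)[\Phi\cO_\pt].
$$
This is therefore $(-1)^i$ times the class of the restriction of $\Phi^iA$ over a general curve in $|H|$. Since $\Phi\cO_\pt$ is a 1-dimensional sheaf, the first assertion follows. If $i=0$ and $d=r\rho$, then $-\rho/a\geq0$, so $\rho=d=0$. For the last assertion apply this to $A_0\subset A$. \done

Let $B$ be a sheaf of dimension $\leq1$ on $Y$. By the lemma, $\Psi^0B$ has $d=r\rho$ and $\Psi^1B$ is a fiber sheaf. If the degree of $B$ is bounded, then $\ch_2(B)$ takes finitely many values, so
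\begin{equation}\label{eq:echi}
\rho(\Psi B)=O(1),\qquad e(\Psi B)=a\,\chi(B)+O(1).
\end{equation}

\begin{Lemma}\label{l:large}
Fix $s\in\Z$, and let $B$ be a semistable 1-dimensional sheaf on $Y$ of bounded degree. If $\chi(B)\gg0$, then $\Psi B$ is a sheaf in $\cT_{(r,s)}$. If $\chi(B)\ll0$, then $\Psi^0B\in\cF_{(r,s)}$.
\end{Lemma}

\pf Let $\chi(B)\gg0$. By (\ref{eq:echi}), every 1-dimensional quotient $B'$ of $B$ has $e(\Psi B')\gg0$. A nonzero $B_1$ would be such a quotient with $e(\Psi B_1)=-e(\Psi^1B)\leq0$. So $\Psi B$ is a sheaf. If $A\in\cF_{(r,s)}$ were a nonzero quotient of $\Psi B$, then $B'=\Phi^1A$ would be a 1-dimensional quotient of $B$ with $\Psi B'=A$. This gives $\nu(A)>(r,s)$, a contradiction.

Let $\chi(B)\ll0$, and let $A$ be the $\cT_{(r,s)}$-part of $\Psi^0B$. Both $A$ and $\Psi^0B/A$ are WIT$_1$, so $\Phi^1A\subset B_0\subset B$. If $A\neq0$, then $d(A)=r\rho(A)$ and $e(A)\ll0$ by (\ref{eq:echi}). This is impossible in $\cT_{(r,s)}$. \done

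\begin{Lemma}\label{l:pair}
Let $G$ be an $(r,s)$-sheaf, and let $V$ be the sheaf $\Phi(\cO_\Sigma(D))$.
\begin{enumerate}
\item $\Phi G$ is a complex $V\to P$, where $P$ is an extension of $\Phi\cO_Z$ by $\Phi^1G_v$. The cokernel $Q=\Phi^1G$ has dimension $\leq1$.
\item $\Hom(B,P)\subset\Hom(\Psi B,G)$ for every vertical sheaf $B$ on $Y$.
\item If the type of $G$ is fixed, then $\cO(D)$ belongs to a finite set and the multiplicity of $P$ is bounded, independently of $s$.
\end{enumerate}
\end{Lemma}

\pf The cone of $G\to\cO_\Sigma(D)$ has cohomology $G_v$ in degree $-1$ and $\cO_Z$ in degree 0. These are WIT$_1$ and WIT$_0$ respectively, so the transform $P$ of the cone is a sheaf. The quotient $G_1$ of $G$ factors through $G^v$, so it has $d\geq r\rho$. Lemma~\ref{l:wit} now gives $\dim Q\leq1$. Part 2 follows from $\Hom(B,V)=\Hom(\Psi^1B,\cO_\Sigma(D))=0$.

Let $d_C$ and $d'_C$ be the Euler characteristics of $G_v$ and $G^v$ over the generic point of $C$. Then
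$$
\pi_*\ch_2(G)=D-\tfrac12K_S+\sum d_CC,\qquad d_C\leq ra_C\leq d'_C.
$$
Over that point $G^v/G_v$ is a quotient of $\cO_\Sigma$ which is killed by the $a_C$-th power of an equation of $C$. Hence $d'_C-d_C\leq a_C$. So there are finitely many possibilities for the classes of the curves $C$ and for the numbers $a_C$ and $d_C$. These determine $\cO(D)$ and bound the multiplicity of $\Phi^1G_v$. \done

\begin{Proposition}\label{p:bounded}
Fix $r$.
\begin{enumerate}
\item On $(r,s)$-sheaves of a fixed type, $L$ is bounded below independently of $s$.
\item The sheaves of a fixed class which are $(r,s)$-sheaves for some $s$ form a bounded family.
\item A nonzero $A\in\cW_{r,s}$ with $\ch_1(A)=\pi^*\gamma$ has $\pi_*\ch_2(A)=r\gamma$ and $L(A)>0$. The objects of $\cW_{r,s}$ with $\rho$ and $L$ bounded form a bounded family.
\end{enumerate}
\end{Proposition}

\pf We use two standard facts. First, if the leading coefficients of the Hilbert polynomials of some quotients of a fixed sheaf are bounded, then the next coefficient is bounded below. This follows from Grothendieck's lemma \cite[Lemma 1.7.9]{HL}. Second, pure sheaves of dimension 1 or 2 with bounded multiplicity and with maximal slope bounded above have $\chi$ bounded above, provided that in dimension 2 their slope is bounded as well. Those with bounded $\chi$ form a bounded family \cite[Theorem 4.4]{La}.

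Let $P'$ be the image of $V\to P$. We have
$$
L(G)=\omega\cdot\ch_2(P')+\deg Q-\omega\cdot\ch_2(V),
$$
so the first fact gives part 1. Now fix the class of $G$. Then $\omega\cdot\ch_2(P')$ and $\deg Q$ are bounded. Let $T\subset P$ be the largest subsheaf of dimension $\leq1$. Every pure 2-dimensional quotient of $P$ contains a quotient of $V$ with cokernel of dimension $\leq1$. So the slopes of such quotients are bounded below. It follows that $\deg T$, the slope of $P/T$ and the maximal slope of $P/T$ are bounded.

Suppose that $s\geq0$. A semistable 1-dimensional quotient $B$ of $Q$ gives a nonzero map $G\to\Psi^0B$. By Lemma~\ref{l:large} for $(r,0)$, the number $\chi(B)$ is bounded below. Thus the minimal slope of $Q$ and $\chi(Q)$ are bounded below. So is $\chi(P')$, and $\chi(P')+\chi(Q)=\chi(P)$ is bounded. Hence $P'$ and $Q$ lie in bounded families.

Suppose that $s\leq0$. By Lemma~\ref{l:pair} and Lemma~\ref{l:large} for $(r,0)$, the sheaf $T$ has no 0-dimensional subsheaf and its maximal slope is bounded above. So $\chi(T)$ and $\chi(P/T)$ are bounded above, and their sum is bounded. Hence $T$ and $P/T$ lie in bounded families.

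In both cases $P$, and therefore $G$, lies in a bounded family. This proves part 2.

If $A\in\cW_{r,s}$, then $d_C=ra_C$ for each component $C$, and $s\rho\leq e<(s+1)\rho$. So $B=\Phi^1A$ is 1-dimensional of degree $L(A)$, and (\ref{eq:echi}) bounds $\chi(B)$. Since $\Hom(B',B)=\Hom(\Psi B',A)$, the sheaf $B$ is pure, and Lemma~\ref{l:large} for $(r,s+1)$ bounds its maximal slope. \done

\begin{Lemma}\label{l:open}
Consider a flat family, over a base of finite type, of pure 2-dimensional sheaves $G$ with $\ch_1$ equal to $\Sigma+\pi^*\alpha$ or to $\pi^*\alpha$. Each of the conditions $\Hom(\cT_{(r,s)},G)=0$ and $\Hom(G,\cF_{(r,s)})=0$ is open. For $\pm s\gg0$ it is equivalent on the family to the condition for $(r,\pm\infty)$.
\end{Lemma}

\pf Failure of either condition is preserved under specialization, because Quot schemes are proper. So it suffices to prove constructibility. By Lemma~\ref{l:wit}, the first condition for $s=+\infty$ says that $G_v$ is WIT$_1$, and the second for $s=-\infty$ says that $\dim\Phi^1G\leq1$. Both are constructible by generic flatness. The other two infinite cases are of the same form for a nearby $r$, as in (\ref{eq:slide}).

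Let $s$ be finite. Once the condition on $G_v$, respectively on $\Phi^1G$, is imposed, we have only to test saturated subsheaves with $d=r\rho$ and $e\geq s\rho$, respectively pure quotients with $d=r\rho$ and $e<s\rho$. By Grothendieck's lemma for $\Sigma+\pi^*H$, these lie in finitely many Quot schemes. This proves constructibility.

The loci are monotone in $s$. By Grothendieck's lemma again, their limits are the loci for $s=\pm\infty$. A monotone sequence of constructible sets with constructible limit is eventually constant. \done

\section{Counting $t$-sheaves and Proof of Proposition \ref{p:adm}}\label{s:count}

By Section~\ref{s:sheaves}, the $t$-sheaves of class $v$ have a moduli space of finite type which is open in the space of simple sheaves. Let $\sN_t(v)$ be its Euler characteristic weighted by the Behrend function.

We use the wall-crossing formula of Joyce and Song \cite{JS} in the following form (see \cite{Br,To,BR,BCR}). We work in ${\rm Coh}(W)$, or in the abelian category generated by $\cO_W$ and ${\rm Coh}_{\leq1}(W)[-1]$. Let $\cW$ be a subcategory closed under extensions and direct summands, and let $\cM,\cM'$ consist of objects with only scalar endomorphisms. Suppose that all three are open and of finite type in each class. Suppose also that each class has only finitely many decompositions into classes from $\cW$ and at most one class from $\cM$ or $\cM'$. If $1_\cW*1_\cM=1_{\cM'}*1_\cW$ in the motivic Hall algebra, then the generating series of weighted Euler characteristics of $\cM$ and $\cM'$ satisfy
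\begin{equation}\label{eq:JS}
\sN'=\exp(\cJ)\,\sN,\qquad\cJ(X^v)=\sum_w(-1)^{\chi(w,v)}\chi(w,v)\,J(w)\,X^{v+w}.
\end{equation}
Here the $J(w)$ are rational numbers attached to the classes of $\cW$. They do not change when $\cW$ and $w$ are twisted by a line bundle.

Fix an effective class $\alpha$. Let $\sN_t=\sum\sN_t(v)X^v$, where the sum is over the classes of type $(\alpha,-\frac12K_S)$.

\begin{Proposition}\label{p:wall}
Let $r\in\frac1N\Z$ and $\kappa=[\cO_f]+r[\cO_\pt]$. For $c\gg0$ we have
$$
(1-X^{N\kappa})^c\,\big(\sN_{(r,+\infty)}-\sN_{(r,-\infty)}\big)=0.
$$
\end{Proposition}

\pf Let $t=(r,s)$ and $t'=(r,s+1)$. Consider the sheaves $G$ with $\ch_1(G)-\Sigma$ pulled back from $S$ and $\Hom(\cT_{t'},G)=0=\Hom(G,\cF_t)$. Taking the $\cT_t$-part of $G_v$ writes $G$ uniquely as an extension of a $t$-sheaf by an object of $\cW_{r,s}$. Taking the $\cF_{t'}$-part of $G^v$ writes $G$ uniquely as an extension of an object of $\cW_{r,s}$ by a $t'$-sheaf. Conversely, all extensions of these two kinds satisfy both vanishing conditions. This is the required identity in the Hall algebra. Proposition~\ref{p:bounded} and Lemma~\ref{l:open} give the other hypotheses of (\ref{eq:JS}).

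Twisting by $s\pi^*H$ takes $\cW_{r,0}$ to $\cW_{r,s}$ and takes $w$ to $w+s\rho(w)\kappa$. We have $\chi(\kappa,w)=0$, and $\chi(\kappa,v)=\pm1$ for the class $v$ of a $t$-sheaf. Put $\zeta=-X^\kappa$, allowing rational exponents. Then the operator $\cJ$ for $\cW_{r,s}$ has the form
$$
\sum_{\rho\geq1}\zeta^{s\rho}(\cJ_\rho+s\cJ'_\rho),
$$
where $\cJ_\rho$ and $\cJ'_\rho$ are independent of $s$ and commute with $\zeta$. By Proposition~\ref{p:bounded} they act on any series on whose support $L$ is bounded below. Note that $L(\kappa)=0$.

Let $U^n_s$ be the generating series of $(r,s)$-sheaves of the finitely many types $(\alpha-\gamma,-\frac12K_S-r\gamma)$, where $\gamma$ and $\alpha-\gamma$ are effective or zero and $H\cdot(\alpha-\gamma)=n$. Formula (\ref{eq:JS}) becomes
$$
U^n_{s+1}-U^n_s=\sum_{\rho=1}^n\zeta^{s\rho}\,C_\rho(s)\,U_s^{n-\rho},
$$
where $C_\rho(s)$ is a polynomial in $s$ whose coefficients are operators commuting with $\zeta$. Let ${\sf S}$ be the shift $s\mapsto s+1$, and put $\Pi_n({\sf S})=\prod_{\rho=1}^n({\sf S}-\zeta^\rho)$.

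We claim that $({\sf S}-1)\Pi_n({\sf S})^cU^n=0$ for $c\gg0$. This is clear for $n=0$. If it holds for $n-\rho$, then the $\rho$-th term on the right is killed by a power of $\prod_{i=\rho}^n({\sf S}-\zeta^i)$. The claim follows by induction.

Thus $\Pi_n({\sf S})^cU^n_s$ does not depend on $s$. Take $n=H\cdot\alpha$, so that $U^n_s=\sN_{(r,s)}$. By Proposition~\ref{p:bounded} and Lemma~\ref{l:open}, each coefficient of this series equals that of $\sN_{(r,\pm\infty)}$ for $\pm s\gg0$. Hence $\Pi_n(1)^c$ kills the difference of the two limits. Finally, $\Pi_n(1)$ divides a power of $1-\zeta^N=1-X^{N\kappa}$. \done

We now take $r=0$. Then $Y=W$, and we normalize the Poincar\'e sheaf so that $\Phi\cO_\Sigma=\cO_W$, $[\Phi\cO_\pt]=[\cO_f]$ and $[\Phi\cO_f]=-[\cO_\pt]$.

\begin{Proposition}\label{p:PT}
The series $\sN_{(0,+\infty)}$ is supported on the classes $v$ with $\ch(\Phi v)=(1,0,-\beta,-j)$ and $\pi_*\beta=\alpha$. For these classes $\sN_{(0,+\infty)}(v)=P_{j,\beta}$.
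\end{Proposition}

\pf Let $\cT'$ consist of the fiber sheaves which are WIT$_0$ for $\Psi$. Equivalently, all their nonzero quotients have $\chi>0$ (see \cite[Section 1]{OS}). Following \cite{BS,OS}, call $I=[\cO_W\to P]$ a {\em $\cT'$-pair} if $\dim P\leq1$, the cokernel $Q$ lies in $\cT'$, and $\Hom(\cT',P)=0$. We first show that $\Phi$ identifies our sheaves with the $\cT'$-pairs such that $\pi_*\ch_2(P)=\alpha$.

Let $G$ be a $(0,+\infty)$-sheaf. Its quotient $G_1$ lies in $\cT_{(0,+\infty)}$ and has $d\leq0$, so it is a fiber sheaf. Hence $Q\in\cT'$. Lemma~\ref{l:pair} gives $\Hom(\cT',P)=0$. Over the complement of finitely many points of $S$, the sheaf $P$ is a quotient of $\pi^*\cO(D)$ and equals the WIT$_0$ sheaf $\Phi^1G_v$. If it were 2-dimensional, it would there have a quotient $\pi^*\cO_C(D)=\Phi^0(\cO_{\Sigma\cap\pi^{-1}C}(D))$. This is impossible, since that sheaf is WIT$_1$. So $\dim P\leq1$. Then all $d_C$ vanish, and the type forces $\cO(D)=\cO_S$. The computation in Lemma~\ref{l:wit}, applied to every $H$, gives $\pi_*\ch_2(P)=\alpha$.

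Conversely, let $I$ be a $\cT'$-pair and put $G=\Psi I[1]$. The triangles
$$
\Psi P\to G\to\cO_\Sigma,\qquad\Psi({\cal H}^0(I))[1]\to G\to\Psi Q
$$
show that $G$ is a sheaf of the required type with $G_v=\Psi^0P$. A subsheaf $A\in\cT_{(0,+\infty)}$ of $G$ is WIT$_1$, and hence a fiber sheaf. Then $\Hom(A,\Psi P)=\Hom(\Phi^1A,P)=0$, so $A=0$. For $A\in\cF_{(0,+\infty)}$ we have
$$
\Hom(G,A)=\Hom(I,\Phi^1A[-1])=\Hom(Q,\Phi^1A)=\Hom(\Psi Q,A)=0.
$$
So $G$ is a $(0,+\infty)$-sheaf. As $\Phi$ is an equivalence, the identification preserves Behrend functions.

It remains to compare $\cT'$-pairs with stable pairs. For $B\in\cT'$ we have $H^1(B)=\Ext^2(\cO_\Sigma,\Psi B)=0$, because the divisor $\Sigma$ meets the support of $\Psi B$ in a finite set. So the $\cT'$-pairs are the pairs which \cite{BCR} attaches to the torsion class $\cT'$, and the stable pairs are those attached to the 0-dimensional sheaves. The Hall algebra identity of \cite{BCR} relates the two, with $\cW$ the pure 1-dimensional sheaves in $\cT'$, shifted by $[-1]$.

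These sheaves have curve class $nf$ and Euler characteristic $l$ with $n,l>0$, and are open and bounded in each class. For pairs of a given curve class, $\chi(P)$ is bounded below. So (\ref{eq:JS}) applies. The Euler form $\chi(w,v)=\pm l$ does not depend on the pair. Hence the two generating series differ by a factor which is independent of $\alpha$.

We compute this factor at $\alpha=0$. The sheaves $G$ are then the ideals $I_Z\subset\cO_\Sigma$. Their moduli space is the smooth even-dimensional variety $\Hilb^n(S)$, because $H^0(K_S)=0$. Their generating series is therefore $\prod(1-q^n)^{-12}$. By Theorem~\ref{t:known} this is also the stable pair series of the classes $nf$. So the factor is 1. \done

\noindent{\bf Proof of Proposition \ref{p:adm}.}
The symmetry is part of Theorem~\ref{t:known}. Fix $\alpha$ of degree $k$ and $\mu\in E_8$, write $m=m(\alpha)$, and put
$$
\sP(q,y)=\sum P_{j,\beta}\,q^{\Sigma\cdot\beta}(-y)^j\ \in\ \Q((y))((q)).
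$$
The sum is over all $j$ and all $\beta$ with $\alpha_1=\alpha$ and $\lambda(\alpha_2)=\mu$. Up to a power of $q$, this is the coefficient of $\ee((\mu,x))$ in $Z_\alpha$. By Proposition~\ref{p:PT} it is also the part of $\sN_{(0,+\infty)}$ lying in one coset of $\Z[\cO_f]+\Z[\cO_\pt]$, with $X^{[\cO_f]}=-y$ and $X^{[\cO_\pt]}=q^{-1}$.

Twisting by $E=\Sigma-\pi^*(\alpha+K_S)$ raises $d/\rho$ by 1. So it is a bijection from $(0,+\infty)$-sheaves to $(1,+\infty)$-sheaves. We have $\ch_1(G)\cdot E=-2mf$, and by Riemann-Roch
$$
j=-\chi(\cO_\Sigma,G)=\Sigma\cdot\ch_2(G)+\tfrac12K_S\cdot(\alpha+K_S)=E\cdot\ch_2(G).
$$
So the twist adds $-2m[\cO_f]+(j-m)[\cO_\pt]$ to the class of $G$. The part of $\sN_{(1,+\infty)}$ in our coset is thus $q^my^{-2m}\sP(q,y/q)$. By (\ref{eq:slide}) and Proposition~\ref{p:wall} for $r=\frac1N,\frac2N,\dots,1$ we obtain
\begin{equation}\label{eq:cross}
\Pi\cdot\sP(q,y)=\Pi\cdot q^my^{-2m}\sP(q,y/q),\qquad\Pi=\prod_{i=1}^N(1-y^Nq^{-i})^c .
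\end{equation}
We take $c$ divisible by 8 and so large that $M=m+cN^2/2$ is positive.

By the triple product formula, $\theta_1(\tau,Nz)^c$ is the product of $\Pi$, a monomial, and
$$
\prod_{i\geq0}(1-y^Nq^i)^c\prod_{i>N}(1-y^{-N}q^i)^c.
$$
This last series lies in both $\Q((y))((q))$ and $\Q((y/q))((q))$, and so does the series (\ref{eq:cross}). Their product is given by the same finite sums in either ring. Using the elliptic law of $\theta_1$, we conclude that $\varphi=\theta_1(\tau,Nz)^c\,\sP$ satisfies $\varphi(q,y)=q^My^{-2M}\varphi(q,y/q)$ coefficient by coefficient. Therefore
$$
\varphi=\sum_{l\bmod2M}h_l(q)\sum_{j\equiv l\bmod 2M}q^{j^2/4M}y^j
$$
with formal Laurent series $h_l$ in $q^{1/4M}$.

By Theorem~\ref{t:known}, the Taylor coefficients of $\varphi$ in $z$ converge for $0<|q|<1$. They are linear combinations of the $h_l$, weighted by the Taylor coefficients of the $2M$ theta functions above. For each $\tau$ these theta functions are linearly independent functions of $z$. By Cramer's rule, the $h_l$ converge for $0<|q|<1$. So $\varphi$ is a holomorphic function of $(\tau,z)$.

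By (\ref{eq:xlaw}), finitely many $\mu$ determine $Z_\alpha$. Hence $\theta_1(\tau,Nz)^cZ_\alpha$ is holomorphic. The transformation laws hold for $Z_\alpha$ because they hold for its Laurent expansion at $z=0$. Thus $Z_\alpha\in\Jac_{k,m}$. \done

\section{Uniqueness and Proof of Theorem \ref{t:unique}}\label{s:unique}

\begin{Lemma}\label{l:valence}
Let $\phi\in\Jac_{k,m}$ be nonzero, and suppose that the coefficients of the $q$-expansion of $(2-y-y^{-1})\phi$ are Laurent polynomials in $y$. Then $m\geq-1$. If moreover every monomial $q^n\ee((\mu,x))$ occurring in $\phi$ satisfies $n-|\mu|^2/2k\geq m/k$, then
\begin{equation}\label{eq:ineq}
(k-6)\,m\geq5k.
\end{equation}
\end{Lemma}

\pf The poles of $\theta_1(\tau,z)^2\phi$ lie along torsion sections $z\in\Q+\Q\tau$. By hypothesis there is none with $z\in\Q$. Every torsion section is equivalent under $SL_2(\Z)$ to one with $z\in\Q$. So $\theta_1^2\phi$ is holomorphic. By (\ref{eq:zlaw}) it has $2m+2$ zeros in a period parallelogram for general $(\tau,x)$. Hence the order $o$ of $\phi$ along $z=0$ satisfies $-2\leq o\leq2m$.

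Write the coefficient of $z^o$ as $\sum_\mu g_\mu(\tau)\Theta_{k,\mu}(\tau,x)$. By (\ref{eq:modlaw}), the nonzero vector $g=(g_\mu)$ is modular of weight $o-10$ for a unitary representation. Under the second hypothesis $g=O(q^{m/k})$. Then $\eta^{-24m/k}g$ is holomorphic, bounded at the cusp, and modular of weight $o-10-12m/k$ with a unitary multiplier. A nonzero form of this kind has nonnegative weight. So $2m-10\geq12m/k$, which is (\ref{eq:ineq}). \done

\noindent{\bf Proof of Theorem \ref{t:unique}.}
The series $Z_k$ has the stated properties by Proposition~\ref{p:adm} and Theorem~\ref{t:known}. Let $\delta$ be the difference of two series with these properties, and suppose that $\delta\neq0$. By Lemma~\ref{l:valence}, $\delta_\alpha\neq0$ implies $m(\alpha)\geq-1$. Choose $\alpha$ with $\delta_\alpha\neq0$ and $m=m(\alpha)$ minimal.

By symmetry, every class $\alpha_2$ which occurs in $\delta_\alpha$ has $m(\alpha_2)\geq m$. In view of (\ref{eq:m}), this is the second hypothesis of the lemma. So (\ref{eq:ineq}) holds. But $(k-6)m\leq4<5k$ for $2\leq k\leq6$ and $m\geq-1$. \done

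\section{The 2-sectional part and Proof of Theorem \ref{t:main}}\label{s:two}

Denote the right hand side of (\ref{eq:main}) by $Z'$. We check that it has the two properties in Theorem~\ref{t:unique}. For a function $g$ of $(\tau,x)$ we abbreviate $g(\tau_1,x_1)g(\tau_2,x_2)$ to $g^{\otimes2}$.

\begin{Lemma}\label{l:cand}
The series $Z'$ is admissible of degree 2.
\end{Lemma}

\pf Exchanging $q_1$ and $q_2$ fixes $\Delta_2$ and takes $\ell_{ij}$ to $\ell_{ji}$. So $Z'$ is symmetric. We now expand in $q_1$. From (\ref{eq:Delta}) we get
$$
\Delta_2^{\,4}=q_1\,\eta(\tau_2)^{12}\theta_1(\tau_2,z)^4\exp\Big(-4\sum_{n\geq1}q_1^n\,(\phi_{0,2}|V_n)(\tau_2,z)\Big),
$$
where $\phi_{0,2}|V_n$ is a weak Jacobi form of weight 0 and index $2n$ \cite[\S4]{EZ}. So the coefficient of $q_1^h$ in $\Delta_2^{-4}$ has weight $-8$, index $2h$ and trivial character, and its poles lie at lattice points. From (\ref{eq:ell}) we get
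\begin{equation}\label{eq:ell2}
\ell_{ij}=\sum_{a,b\in\Lambda_i}\epsilon_i(a)\epsilon_i(b)\,q_1^{(a^2+b^2)/2}\,\theta_j(\tau_2,(a+b)z)\,\theta_j(\tau_2,(a-b)z).
\end{equation}
Here $a\pm b$ are integers, and the coefficient of $q_1^h$ has weight 1 and index $2h$. The lowest coefficient is $4\theta_j\theta_j(\tau_2,z)$ for $i=2$ and $\theta_j^2$ otherwise. So the coefficient of $q_1^h$ in $\ell_{ij}^{-2}$ has weight $-2$, index $2h$ and period 1 in $z$, and its poles lie at 2-torsion points.

The substitution $\tau_2\mapsto\tau_2+1$ exchanges $j=3$ and $j=4$, and $\tau_2\mapsto-1/\tau_2$ exchanges $j=2$ and $j=4$. The functions $\Theta^{(j)}$ have weight 4, satisfy (\ref{eq:xlaw}) with $k=2$, and are permuted in this way without signs. The coefficients of $(-1)^j\ell_{ij}^{-2}$ are permuted like the functions $(-1)^j\theta_j^{-4}$, that is, with the sign $-1$ for both substitutions. So the sum over $j$ in (\ref{eq:main}) has weight $4-2-8=-6$ and character $\xi=\xi^3$.

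In particular the exponents of $q_2$ lie in $\Z+\frac12$, and by symmetry so do those of $q_1$. This is what 2-sectional classes require. Finally, $\Theta^{(i)}(\tau_1,x_1)$ involves only the monomials $q_1^{|\lambda|^2/4}\ee((\lambda,x_1))$. Hence $Z'_\alpha$ has index $2\big(n(\alpha)-\frac12-\frac14|\lambda(\alpha)|^2\big)=m(\alpha)$ in $z$. \done

\begin{Lemma}\label{l:poles}
The coefficients of $(2-y-y^{-1})(Z'-R_2)$ are Laurent polynomials in $y$.
\end{Lemma}

\pf By Theorem~\ref{t:known},
$$
R_2=\tfrac12Z_0\big(G_1^2+G_1(2\tau_1,2\tau_2,2z,2x_1,2x_2)\big),\qquad
G_1=\frac{Z_1}{Z_0}=\frac1{u^2}\Big(\frac\Theta{\eta^{12}}\Big)^{\otimes2}+O(1).
$$
The leading term of $G_1$ is the formula of \cite{HSS}.

Call a series in $q_1,q_2$ a unit if it is a constant multiple of a monomial times a power series with constant term 1 and coefficients in $\Q[y^{\pm1}]$. Then $\Delta_2/(y^{1/2}-y^{-1/2})$, $\ell_{22}/(y^{1/2}+y^{-1/2})$ and all the other $\ell_{ij}$ are units. For $\ell_{22}$ this holds because exactly one of $a\pm b$ in (\ref{eq:ell2}) is odd.

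So on $\C^*$ the coefficients of $Z'$ and of $R_2$ have a pole of order at most 4 at $y=1$, a pole of order at most 2 at $y=-1$, and no other pole. They are invariant under $y\mapsto y^{-1}$, so they are even in $u$ and in $v=u-\pi$. It is therefore enough to compare the coefficients of $u^{-4}$ and of $v^{-2}$.

{\it The pole at $y=1$.} We have $\phi_{0,2}(\tau,0)=6$, so $\Delta_2^{\,4}\sim u^4(\eta^{24})^{\otimes2}$. Also $\ell_{ij}=\theta_i(\tau_1,0)^2\theta_j(\tau_2,0)^2$ at $z=0$. By Proposition~\ref{p:theta} of the Appendix,
$$
Z'\sim\frac{128}{u^4}\Big(\frac{\Theta^2}{16\,\eta^{36}}\Big)^{\otimes2}=\frac1{2u^4}\Big(\frac{\Theta^2}{\eta^{36}}\Big)^{\otimes2}\sim R_2 .
$$

{\it The pole at $y=-1$.} At $z=\frac12$ we have $\xi_2=0$ and $\xi_3\xi_4=1$, so $\phi_{0,2}(\tau,\frac12)=2$. Thus the sums of $c(n,l)$ over even $l$ and over odd $l$ are 4 and 2 for $n=0$, and both vanish for $n>0$. With $\psi=\eta(\tau)^2\eta(2\tau)^2$ this gives
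$$
\Delta_2^{\,4}\big|_{z=1/2}=16\,(\psi^4)^{\otimes2}.
$$
Formula (\ref{eq:ell2}) can be rewritten as
$$
\ell_{22}=2\sum_{a\ {\rm odd}}\ \sum_{b\ {\rm even}}q_1^{(a^2+b^2)/4}\,\theta_2(\tau_2,az)\,\theta_2(\tau_2,bz).
$$
As $v\to0$ we have
$$
\theta_2(\tau,az)\sim-(-1)^{\frac{a-1}2}a\,v\,\eta(\tau)^3,\qquad\theta_2(\tau,bz)\to(-1)^{\frac b2}\,\frac{2\eta(2\tau)^2}{\eta(\tau)}.
$$
We insert these and use the classical identities
$$
\sum_{a\ {\rm odd}}(-1)^{\frac{a-1}2}a\,q^{a^2/4}=2\eta(2\tau)^3,\qquad\sum_{b\ {\rm even}}(-1)^{\frac b2}q^{b^2/4}=\frac{\eta(\tau)^2}{\eta(2\tau)}.
$$
The result is $\ell_{22}\sim-8v\,\psi^{\otimes2}$. Hence
$$
Z'\sim\frac{128}{16\cdot64\,v^2}\Big(\frac{\Theta^{(2)}}{\psi^6}\Big)^{\otimes2}
=\frac1{8v^2}\Big(\frac{\Theta(2\tau,2x)}{\eta(\tau)^{12}\eta(2\tau)^{12}}\Big)^{\otimes2}\sim R_2 .
$$
\done

\noindent{\bf Proof of Theorem \ref{t:main}.}
By Lemmas~\ref{l:cand} and \ref{l:poles}, Theorem~\ref{t:unique} applies to $Z'$ with $k=2$. Hence $Z'=Z_2$. \done

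\section{The 2-sectional prepotential}\label{s:prep}

\begin{Corollary}\label{c:genus0}
Let $\partial=q\,d/dq$. The coefficient of $p^2$ in the genus zero prepotential of $W$ is
$$
\sum_{k(\beta)=2}N_{0,\beta}\,\bq^\beta=128\,\Big(\frac1{\eta^{12}}\sum_{j=2}^4(-1)^j\,\Theta^{(j)}\,\partial\big(\theta_j^{-4}\big)\Big)^{\otimes2}.
$$
\end{Corollary}

\pf The left hand side is the coefficient of $u^{-2}$ in $Z_2/Z_0-\frac12G_1^2$. The exponents of the products $\chi_{10}$ and $\Delta_2^{\,2}$ are the coefficients of the weak Jacobi forms
$$
2\phi_{0,1}=24-2E_2u^2+O(u^4),\qquad2\phi_{0,2}=12-2E_2u^2+O(u^4).
$$
So $\chi_{10}=\Delta_2^{\,2}(\eta^{12})^{\otimes2}(1+O(u^4))$. By Proposition~\ref{p:theta} it follows that, up to $O(1)$, the series $\frac12Z_0G_1^2$ is the right hand side of (\ref{eq:main}) with each $\ell_{ij}$ replaced by its value at $z=0$. On the other hand, (\ref{eq:ell}) gives
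$$
\ell_{ij}=(1-2u^2\partial_1\partial_2)\,\theta_i(\tau_1,0)^2\theta_j(\tau_2,0)^2+O(u^4).
$$
So the coefficient of $u^2$ in $\ell_{ij}^{-2}$ is $\partial(\theta_i^{-4})(\tau_1)\cdot\partial(\theta_j^{-4})(\tau_2)$, and the formula follows. \done

Regard $S_i$ as the blow-up of $\BP^2$ in nine points. Let $\gamma_0$ be the class of a line through one of the points, and $\gamma_1$ the class of a cubic through seven of them. Expanding (\ref{eq:main}) and using (\ref{eq:GV}) gives the following Gopakumar-Vafa invariants. For these classes they vanish in genus greater than 2.

\begin{center}
Table 1.

\medskip
\begin{tabular}{c|rrr}
$(\alpha_1,\alpha_2)$&$n_{0,\beta}$&$n_{1,\beta}$&$n_{2,\beta}$\\ \hline
$(\gamma_0,\gamma_0)$&$32$&$0$&$0$\\
$(\gamma_0,\gamma_1)$&$320$&$16$&$0$\\
$(\gamma_1,\gamma_1)$&$3200$&$640$&$-8$
\end{tabular}
\end{center}

\begin{Remark}{\rm
Two entries can be compared with the geometry directly. The class $(\gamma_0,\gamma_1)$ contains 16 curves made of two sections joined by an elliptic fiber. The class $(\gamma_1,\gamma_1)$ contains four families of chains made of two sections and two elliptic fibers. Each family is parametrized by $\BP^1$, so it is expected to contribute $-2$.}
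\end{Remark}

\section{Appendix: The square of the theta function of $E_8$}\label{s:app}

\begin{Proposition}\label{p:theta}
We have
$$
\sum_{j=2}^4(-1)^j\,\frac{\Theta^{(j)}(\tau,x)}{\theta_j^4}=\frac{\Theta(\tau,x)^2}{16\,\eta^{12}}.
$$
\end{Proposition}

\pf Passing from two lattice vectors to their sum and difference gives
$$
\Theta(\tau,x)^2=\sum_{\mu\in E_8/2E_8}\Theta_{2,\mu}(\tau,0)\,\Theta_{2,\mu}(\tau,x).
$$
The Weyl group has three orbits on $E_8/2E_8$. They are the zero class, the 120 classes which contain two roots, and the 135 classes which contain sixteen vectors of norm 4. Let $A_0,A_1,A_2$ be the sums of $\Theta_{2,\mu}(\tau,x)$ over these orbits. Then
$$
\Theta^{(2)}=A_0,\qquad16\,\Theta^{(3)}=A_0-A_1+A_2,\qquad16\,\Theta^{(4)}=A_0+A_1+A_2.
$$
On the three orbits, $\Theta_{2,\mu}(\tau,0)$ equals $1$, $2q^{1/2}$ and $16q$ modulo $q^{3/2}$. These are modular forms of weight 4 for $\Gamma(2)$, and such a form is determined by its expansion modulo $q^{3/2}$. Hence they are
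$$
\theta_3^4\theta_4^4+\tfrac1{16}\theta_2^8,\qquad\tfrac1{16}\theta_2^4(\theta_3^4+\theta_4^4),\qquad\tfrac1{16}\theta_2^8 .
$$
Using $\theta_3^4=\theta_2^4+\theta_4^4$ we obtain
$$
\Theta^2=\theta_3^4\theta_4^4\,\Theta^{(2)}-\theta_2^4\theta_4^4\,\Theta^{(3)}+\theta_2^4\theta_3^4\,\Theta^{(4)}.
$$
Now divide by $\theta_2^4\theta_3^4\theta_4^4=16\eta^{12}$. \done

\end{document}
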